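\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\LS}{\operatorname{LS}}

\newtheorem{theo}{{\sc Theorem}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title[Robin spectral determination of generic convex domains]{Robin spectral determination of generic strictly convex domains}
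\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hezari proved that a generic $\Z_2$-symmetric planar domain close to a circle, with a $\Z_2$-symmetric Robin function, has no nontrivial isospectral deformations of the same kind. We show that a Baire generic smooth strictly convex planar domain, paired with an arbitrary smooth Robin function, is determined by its spectrum among all smooth strictly convex domains and all smooth Robin functions. We assume no symmetry, no closeness to a circle, and no deformation joining the two pairs. The domain is also determined by its Dirichlet spectrum and by its unmarked length spectrum. Near a circle, a generic domain is determined by its Dirichlet or Neumann spectrum among all smooth planar domains.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta_{\Omega,K}$ be the Laplacian on a planar domain $\Omega$ with the Robin condition $\partial_nu=Ku$, where $K\in C^\infty(\partial\Omega)$ is real and $\partial_n$ is the inward normal derivative. Building on work of De Simoi, Kaloshin and Wei \cite{DKW}, Hezari \cite{He} showed that every isospectral deformation $(\Omega_s,K_s)$ is trivial, provided that the domains stay in a generic class of $\Z_2$-symmetric domains close to a circle and the Robin functions stay symmetric. In this paper we replace rigidity under deformations by uniqueness, and we remove both the symmetry and the closeness to a circle.

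Strictly convex will always mean that the curvature $\kappa$ is positive. We identify a smooth strictly convex domain with its support function $h$ on $\T=\R/2\pi\Z$, and put
$$\cD=\{h\in C^\infty(\T):\ \rho:=h+h''>0\},\qquad \cS=\{h\in\cD:\ h\text{ is even}\}.$$
Thus $\rho=1/\kappa$, and $\cS$ consists of the domains symmetric about the horizontal axis. Both are Baire spaces in the $C^\infty$ topology. A subset is \emph{generic} if it contains a countable intersection of open dense sets. Throughout, $\cX$ stands for either $\cD$ or $\cS$.

\begin{theo}\label{main}
There is a generic subset $\mathcal C$ of $\cX$ with the following property. Let $\Omega\in\mathcal C$ and $K\in C^\infty(\partial\Omega)$, with $K$ symmetric in the case $\cX=\cS$. If $\tilde\Omega\in\cD$ and $\tilde K\in C^\infty(\partial\tilde\Omega)$ satisfy
$$\Spec(\Delta_{\tilde\Omega,\tilde K})=\Spec(\Delta_{\Omega,K}),$$
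then there is an isometry $\mathcal I$ of $\R^2$ with $\mathcal I(\Omega)=\tilde\Omega$ and $\tilde K\circ\mathcal I=K$.
\end{theo}

The pair $(\tilde\Omega,\tilde K)$ need not be generic, symmetric, or close to $(\Omega,K)$. The case $\cX=\cS$ contains the main theorem of \cite{He}, with a different generic set. Our set comes from a category argument and is not explicit.

Theorem \ref{main} combines a statement about the domain with a statement about the Robin function. In the first, $\LS(\Omega)$ is the length spectrum: the set of positive integer multiples of the perimeter and of the lengths of periodic billiard orbits.

\begin{theo}\label{domain}
For generic $\Omega\in\cX$, a domain $\tilde\Omega\in\cD$ is isometric to $\Omega$ in each of the following cases.
\begin{itemize}
\item[(a)] $\LS(\tilde\Omega)=\LS(\Omega)$.
\item[(b)] The Laplacians of $\Omega$ and $\tilde\Omega$, each with the Dirichlet condition or with some smooth Robin condition, have the same spectrum.
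\end{itemize}
\end{theo}

\begin{theo}\label{Robin}
For generic $\Omega\in\cX$ the following holds. Let $K_1,K_2\in C^\infty(\partial\Omega)$, with $K_1$ symmetric in the case $\cX=\cS$. If $\Spec(\Delta_{\Omega,K_1})=\Spec(\Delta_{\Omega,K_2})$, then $K_1=K_2$.
\end{theo}

The corresponding result of \cite{He} requires $\Omega$ to be symmetric and nearly circular, and the two functions to be symmetric and to agree at a point of the axis. Near a circle we can also drop the convexity of $\tilde\Omega$.

\begin{theo}\label{all}
There is $\delta>0$ such that a generic $\Omega\in\cX$ whose rescaling of perimeter $2\pi$ satisfies $\|\kappa-1\|_{C^1}<\delta$ is determined up to isometry, among all smooth bounded planar domains, by its Dirichlet spectrum. The same is true of its Neumann spectrum.
\end{theo}

To prove Theorem \ref{domain} we use the difference $G_q$ between the lengths of the longest and the shortest orbit that winds once around the boundary with $q$ reflections. We add to a given domain a very small oscillation of high frequency. Its Fourier mode $n$ is measured by $G_n$, and measured again by $G_{n/k}$ whenever $k$ divides $n$. The two measurements are made in slightly different angle variables, and the discrepancy depends on the shape of the original domain. We show that any isospectral domain must carry a similar oscillation, and we recover its shape from the discrepancy. Theorem \ref{Robin} follows from a second high frequency argument, together with the trace invariants used in \cite{He}.

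\textbf{Historical background.} Zelditch \cite{Ze} proved spectral determination within a generic class of analytic domains with a reflectional symmetry. Hezari and Zelditch \cite{HZ} showed that ellipses of small eccentricity are determined among all smooth domains, and removed the genericity assumption from the Dirichlet and Neumann rigidity theorem of \cite{DKW}. Koval \cite{Ko} proved local spectral rigidity of almost every ellipse. Fierobe, Kaloshin and Sorrentino \cite{FKS} proved rigidity under length isospectral deformations for domains with two symmetries near any ellipse. These results apply to particular domains, so a generic statement does not contain them. To our knowledge, however, no dense family of strictly convex domains was known to be determined in $\cD$ by either spectrum, even near a circle.

Guillemin and Melrose \cite{GM1} determined Robin functions with two symmetries on an ellipse; see \cite{PT} for Liouville tables and \cite{V1} for simultaneous deformations of an ellipse and its Robin function. Marvizi and Melrose \cite{MM} introduced the invariants $I_m$ below, and proved that they are spectral under a non-coincidence condition on the length spectrum. Lemma \ref{heard} removes that condition. These invariants give compactness \cite{V3}, but they do not determine every domain \cite{BK}.

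Several of our tools are borrowed. Formal caustics go back to \cite{La, MM}, and the use of the support function follows \cite{BM}. First variations of lengths, read in Fourier modes, are the basis of \cite{ADK,DKW}, and our functions $a,b$ are close relatives of the functions $\alpha,\beta$ of \cite{DKW}. Different resonances acting on the same modes are compared in \cite{HKS,Ko} in the study of integrability. Densities of invariant curves serve as test functions in \cite{GM1,PT,FKS}.

\section{Trace invariants}

\subsection{The wave trace}
Let $\Omega\in\cD$ have perimeter $\ell$, and let $w(t)=\operatorname{Tr}\cos(t\sqrt{-\Delta})$, with the Dirichlet or a Robin condition. By the Poisson relation \cite{AM,GM2,PS}, the positive singularities of $w$ lie in the closure of $\LS(\Omega)$.

A \emph{$(1,q)$ orbit} is a periodic orbit with $q$ reflections that winds once around the boundary. We do not distinguish an orbit from its time reversal. Let $B_q$ be the smallest closed interval containing the lengths of all $(1,q)$ orbits, and let $G_q=|B_q|$. For large $q$ there is exactly one billiard path with $q$ chords that starts at a given $s\in\partial\Omega$, winds once, and returns to $s$ (see Section \ref{loops}). We call it the \emph{$q$-loop} at $s$. Its length $L_q(s)$ is a smooth function, whose critical points correspond to the $(1,q)$ orbits. Hence $B_q$ is the range of $L_q$.

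\begin{theo}[Marvizi--Melrose {\cite[Proposition 6.11]{MM}}; see also \cite{V2,HZ}]\label{MM}
Let $q$ be sufficiently large, and suppose that a neighborhood of $B_q$ contains no lengths of periodic orbits other than $(1,q)$ orbits. Near $B_q$, modulo a smooth function,
$$w(t)=\Re\Big(e^{i\pi r/4}\int_0^\infty\!\!\int_{\partial\Omega}e^{i\xi(t-L_q(s))}\alpha(s,\xi)\,ds\,d\xi\Big),$$
where $r\in\Z$ and $\alpha$ is a classical symbol with principal part $\alpha_0(s)\xi^{1/2}$, $\alpha_0>0$.
\end{theo}

\begin{rem}
The order of the symbol is the corrected one of \cite{V2}, where the Dirichlet case is written out and the Robin case is noted. The boundary condition enters in two places. First, each transversal reflection multiplies the amplitude of the wave kernel $U$ by a classical symbol, which is $1+O(\xi^{-1})$ in the Robin case instead of $-1$. Second, Rellich's identity, which moves the trace to the boundary, becomes
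$$-2w''(t)=\int_{\partial\Omega}\big[h(-\partial_t^2-\partial_s\partial_{s'})+c\big]U(t,s,s')\big|_{s'=s}\,ds,$$
with $c$ smooth and with $h>0$ if the origin is inside $\Omega$. On a loop that leaves and returns at angles $\phi$ and $\phi'$, this operator has the positive principal symbol $h\xi^2(1-\cos\phi\cos\phi')$. The form of the integral is therefore the same.
\end{rem}

An orbit is \emph{non-degenerate} if $1$ is not an eigenvalue of its linearized Poincar\'e map, or equivalently if it is a non-degenerate critical point of the perimeter of inscribed polygons.

\begin{theo}[Guillemin--Melrose \cite{GM2}; see {\cite[Section 2]{He}}]\label{GM}
Let $\gamma$ be a non-degenerate periodic orbit, with reflection points $b_k$ and angles $\phi_k$ with the tangent lines. Suppose that no other orbit has the same length $T$. The leading singularity at $T$ of the difference between the Robin and Neumann wave traces is
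$$\Re\big(C_\gamma\log(t-T+i0)\big)\sum_k\frac{K(b_k)}{\sin\phi_k},$$
where $C_\gamma\ne0$ does not depend on $K$. If $\Omega\in\cS$ and the orbits of length $T$ are $\gamma$ and its mirror image, their contributions add, with the same constant.
\end{theo}

\subsection{The heat trace}\label{heat}
For each of our boundary conditions the coefficient of $t^{-1/2}$ in the heat trace is $\pm\ell/(8\sqrt\pi)$, so the spectrum determines $\ell$. On a fixed domain, the Robin spectrum determines
\begin{equation}\label{Zayed}
\int_{\partial\Omega}(K^2+cK\kappa)\,ds,
\end{equation}
with $c$ a universal constant \cite{Za}. For any smooth bounded planar domain, the Dirichlet or Neumann spectrum determines $\ell$, the Euler characteristic, and
\begin{equation}\label{Melrose}
\int_{\partial\Omega}\kappa^2\,ds,\qquad\int_{\partial\Omega}(\kappa_s^2+c'\kappa^4)\,ds,
\end{equation}
where $c'$ depends only on the boundary condition; see \cite[Section 2]{HZ}.

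\section{Billiard orbits near the boundary}

In this section primes denote derivatives in the normal angle $\psi\in\T$. The boundary is parametrized by $\Gamma(\psi)=(h+ih')e^{i\psi}$, and $ds=\rho\,d\psi$. The Lazutkin coordinate $x\in\T$ and the function $y$ are defined by
$$\lambda=\frac1{2\pi}\int_\T\rho^{1/3}d\psi,\qquad x=\frac1\lambda\int_0^\psi\rho^{1/3},\qquad y=\frac{d\psi}{dx}=\lambda\rho^{-1/3}.$$
We write $\la f\ra$ for the mean of $f$ with respect to $x$. We also define $V$, $a$ and $b$ by
\begin{equation}\label{Vab}
V=y^2+\frac{8y_{xx}}y,\qquad a_x=-\frac{V-\la V\ra}{30},\quad\la a\ra=0,\qquad b=-\frac V{24}-\frac{y^2}8.
\end{equation}
With $z=\rho^{-2/3}$ one has $V=\lambda^2(z+4z'')$ and $b=-\lambda^2(z+z'')/6$.

\subsection{Formal caustics}
A polynomial in $\rho^{\pm1/3},\rho',\rho'',\dots$ has \emph{weight at most $k$} if each of its monomials carries at most $k$ derivatives in total. For a function $H$ on $\T$, put
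$$\cA(\psi,\phi)=2h(\psi)\sin\phi-\int_{\psi-\phi}^{\psi+\phi}H.$$

\begin{lem}\label{formal}
There are unique formal power series $g$ and $D=\sum_{m\geq0}D_m(\psi)\mu^{2m}$ in $\mu^2$, with $D_0>0$, such that $H=h-\mu^2g$ and $\phi=\mu D$ satisfy
\begin{equation}\label{string}
\cA=\tfrac23\mu^3,\qquad\partial_\phi\cA=0.
\end{equation}
Their coefficients of $\mu^{2m}$ have weight at most $2m$, and
$$D_0=\rho^{-1/3},\qquad D_1=D_0\,(z-z'')/30.$$
\end{lem}

\begin{proof}
Integration by parts gives
$$2h\sin\phi-\int_{\psi-\phi}^{\psi+\phi}h=-\int_{-\phi}^{\phi}\big(1-\cos(\phi-|t|)\big)\rho(\psi+t)\,dt.$$
Hence
$$\mu^{-3}\cA=2gD-\tfrac13\rho D^3+\mu^2F+\cdots,\qquad F=\tfrac13g''D^3+\tfrac1{60}(\rho-\rho'')D^5,$$
where the term with $\mu^{2m}$ involves at most $2m$ derivatives of $g$ and $\rho$. This expression must equal $2/3$, and its $D$-derivative must vanish. At order zero we get $D=\rho^{-1/3}$ and $g=\rho^{1/3}/2$. At each later order we get a linear system with the invertible matrix $\left(\begin{smallmatrix}2D_0&0\\2&-2\rho D_0\end{smallmatrix}\right)$, and the bound on the weights follows by induction. The first of these systems gives $D_1=(\partial_DF-F/D_0)/(2\rho D_0)$, which is the stated formula.
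\end{proof}

Dilating the domain shows that $D_m$ is homogeneous of degree $-(2m+1)/3$ in $\rho$, and that the coefficients of $g$ are homogeneous as well. Put $\psi_\pm=\psi\pm\phi(\psi)$. The equations \eqref{string} imply $\partial_\psi\cA=0$, and therefore
\begin{equation}\label{caustic}
H(\psi_\pm)=h\cos\phi\pm h'\sin\phi=\Gamma(\psi)\cdot e^{i\psi_\pm}.
\end{equation}
So $H$ is the support function of a formal caustic, and $\phi$ is the angle of reflection.

Next we define a formal vector field $X=\nu(\psi)\partial_\psi$ by solving $\phi=\frac{\tanh X}X\,\nu$ order by order. The coefficient of $\mu^{2m+1}$ in $\nu$ has weight at most $2m$. From $\phi=\nu-\nu(\nu^2)''/6+\cdots$ we find
\begin{equation}\label{nu}
\nu=\frac{\mu y}\lambda\Big(1+\frac{\mu^2V}{30\lambda^2}+O(\mu^4)\Big),\qquad\frac{\sin\phi}\nu=1+\frac{\mu^2b}{\lambda^2}+O(\mu^4).
\end{equation}
Since $\psi_\pm=(1\pm\tanh X)\psi$, we have
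\begin{equation}\label{flow}
e^{2X}\psi_-=\psi_+.
\end{equation}
Thus the time $2$ flow of $X$ takes each reflection point to the next.

\begin{lem}\label{variation}
If $h$ and $\mu$ are varied with velocities $u$ and $\dot\mu$, then
\begin{equation}\label{var}
\rho\sin\phi\;\dot\phi=u\cos\phi+u'\phi'\sin\phi-\nu^{-1}(X\coth X)\big(u\sin\phi-\mu^2\dot\mu\big).
\end{equation}
\end{lem}

\begin{proof}
Let $W$ be a primitive of $\dot H$ on $\R$. By \eqref{flow} and \eqref{string},
$$(e^{2X}-1)W(\psi_-)=W(\psi_+)-W(\psi_-)=2(u\sin\phi-\mu^2\dot\mu).$$
Let $l_\pm$ be the $\phi$-derivative of $H(\psi\pm\phi)-h\cos\phi\mp h'\sin\phi$. Differentiating \eqref{caustic} in $\psi$ gives $l_\pm\psi_\pm'=\rho\sin\phi$, and varying it gives $\dot H(\psi_\pm)+l_\pm\dot\phi=u\cos\phi\pm u'\sin\phi$. We multiply the latter by $\psi_\pm'$ and average over the two signs:
$$\tfrac12\big(W(\psi_+)+W(\psi_-)\big)'+\rho\sin\phi\;\dot\phi=u\cos\phi+u'\phi'\sin\phi.$$
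Now use $X(e^{2X}+1)=(X\coth X)(e^{2X}-1)$.
\end{proof}

The \emph{Marvizi--Melrose invariants} are the coefficients of $I(\mu)=\int_\T H=\sum I_m\mu^{2m}$. Multiplying \eqref{caustic} by $\psi'_\pm$ and integrating gives the first identity below. The others follow from \eqref{var} with $u=0$.
\begin{equation}\label{identities}
I=\int_\T\rho\cos\phi\,d\psi,\qquad\rho\sin\phi\;\partial_\mu\phi=\frac{\mu^2}\nu,\qquad\frac{dI}{d\mu}=-\mu^2\int_\T\frac{d\psi}\nu.
\end{equation}
In particular, by \eqref{nu},
\begin{equation}\label{I12}
I_0=\ell,\qquad I_1=-\pi\lambda,\qquad I_2=\frac{\pi\la V\ra}{60\lambda}.
\end{equation}

The function $\beta(\tau)=(1-\tau\cot\tau)/\tau^2$ has positive Taylor coefficients in $\tau^2$. Define numbers $\sigma_m$ and $r_m>0$ by $\sum\sigma_m\tau^{2m}=\beta-\beta^2$ and $\sum r_m\tau^{2m}=\beta^2/2$.

\begin{lem}\label{circle}
Let $h=1+t\cos j\psi$ and $\dot\rho=(1-j^2)\cos j\psi$. As $j\to\infty$, the coefficients of $t^2$ in $\int D_m\,d\psi$ and in $I_{m+1}$ are respectively
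$$(\sigma_m+o(1))\,j^{2m}\int\dot\rho^2d\psi\qquad\text{and}\qquad(r_m+o(1))\,j^{2m}\int\dot\rho^2d\psi.$$
\end{lem}

\begin{proof}
At $t=0$ the series $\phi=\nu=\mu+O(\mu^3)$ does not depend on $\psi$. Put $\tau=j\mu$. By \eqref{var}, coefficientwise in $\tau$,
$$\dot\phi=(\cot\phi-j\cot j\phi)\cos j\psi=-\mu\big(\beta(\tau)+o(1)\big)\dot\rho.$$
Let $H^{[2]}$ and $\phi^{[2]}$ be the coefficients of $t^2$. Since $\partial_\phi^2\cA=-2\sin\phi$ at $t=0$, the coefficient of $t^2$ in the critical value of $\cA$ is $\dot\phi^2\sin\phi-\int_{\psi-\phi}^{\psi+\phi}H^{[2]}$, and it vanishes by \eqref{string}. This and the first identity in \eqref{identities} give
$$\int H^{[2]}=\frac{\sin\phi}{2\phi}\int\dot\phi^2,\qquad\int\phi^{[2]}=-\int\dot\rho\,\dot\phi-\frac12\Big(\cot\phi+\frac1\phi\Big)\int\dot\phi^2.$$
It remains to insert the expression for $\dot\phi$.
\end{proof}

The next lemma is due to Vig \cite{V3}. We include the short proof that is now available.

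\begin{lem}\label{apriori}
Let $M\ge4$, and consider domains with $\rho\ge1/N$ and $\|\rho\|_{C^4}\le N$. A bound on $\|\rho\|_{C^M}$ gives a bound on $I_0,\dots,I_{M+1}$, and a bound on these invariants gives a bound on $\|\rho\|_{H^M}$.
\end{lem}

\begin{proof}
If the highest derivative in a monomial occurs only once, integration by parts lowers it. Hence
$$I_{m+1}=\int_\T\big(A_m(\rho)(\rho^{(m)})^2+R_m\big)d\psi,$$
where $R_m$ has weight at most $2m$ and contains only derivatives of order less than $m$. This gives the first claim. By Lemma \ref{circle} and homogeneity, $A_m(\rho)$ is $r_m$ times a power of $\rho$. For $m\ge5$, a monomial of $R_m$ contains at most two factors $\rho^{(m-1)}$, so $\int R_m$ is controlled by $\|\rho\|_{H^{m-1}}$. The second claim follows by induction.
\end{proof}

\subsection{The loop function}\label{loops}
By Lazutkin's normal form \cite{La}, consecutive reflection points with a small step $d=x_k-x_{k-1}>0$ satisfy
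\begin{equation}\label{Laz}
x_{k+1}-2x_k+x_{k-1}=d^4\,r(x_k,d).
\end{equation}
Here $r$ is smooth. Its $C^1$ norm and the admissible size of $d$ are controlled by $\min\rho$ and, say, $\|\rho\|_{C^{20}}$. A $q$-loop has a step of size at most $2\pi/q$, so all its steps are $2\pi/q+O(q^{-3})$. A sequence with $e_0=e_q=0$ satisfies $\max|e|\le q\max|\nabla e|\le q^2\max|\nabla^2e|$, where $\nabla$ is the difference operator. So for fixed endpoints and steps $O(1/q)$, the right side of \eqref{Laz} has Lipschitz constant $O(q^{-2})$ as a function of $\nabla^2x$.

The contraction principle now shows that for $q\ge q_0$ there is a unique $q$-loop at each point, depending smoothly on the point. Moreover, a sequence with the same endpoints and steps $O(1/q)$ that solves \eqref{Laz} up to an error $e$ lies within $O(q^2e)$ of the loop. The threshold $q_0$ is controlled by the same two quantities.

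\begin{lem}\label{loop}
Fix $A\ge10$ and constants $C,C_k$. Let $h\in\cD$, $u\in C^\infty(\T)$ and a large integer $q$ satisfy
$$\rho\ge1/C,\quad\|\rho\|_{C^{20}}+\|u\|_{C^{22}}\le C,\quad\|u\|_{C^1}\le q^{-10},\quad\|\rho\|_{C^k}\le C_kq^{2k/3}\ \ (k\ge0).$$
Truncate the series $H,\phi,\nu$ of $h$ at a sufficiently high order, depending on $A$. Choose $\mu\sim\pi\lambda/q$ and a coordinate $\theta\in\T$ such that
$$\int_\T\frac{d\psi}\nu=2q,\qquad d\theta=\frac\pi q\,\frac{d\psi}\nu.$$
Then the loop function of the domain $h+u$ is
\begin{equation}\label{Lq}
L_q=I(\mu)+\tfrac23q\mu^3+2\pi\sum_{n\in q\Z}c(q,n)e^{in\theta}+O\big(q^7\|u\|_{C^1}^2+q^{-A}\big),
\end{equation}
where
$$c(q,n)=\Big\la uy\,\frac{\sin\phi}\nu\,e^{-in\theta}\Big\ra.$$
If $u=0$, the reflection points of a $q$-loop are equally spaced in $\theta$, and its angles are the values of $\phi$ there, up to $O(q^{-A})$. The estimates depend only on $A,C,C_k$.
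\end{lem}

\begin{proof}
After a translation, $h$ is bounded in terms of $\rho$. Put $\Lambda=q^{2/3}$. By the bounds on the weights, the functions $h,h',H,\Lambda\phi,\Lambda\nu$ are bounded with all derivatives in the variables $\Lambda\psi$ and $\Lambda\mu\in[-1,1]$. So are the errors made by the truncated series in \eqref{string}, \eqref{caustic} and \eqref{flow}. These errors vanish to high order at $\mu=0$, and $\Lambda\mu=O(q^{-1/3})$. By Taylor's formula we can make them $O(q^{-2A})$.

Let $\psi_k$ be the points with coordinates $\theta+2\pi k/q$, which form an orbit of the time $2$ flow of $X$. Put $\vartheta_k=\psi_k+\phi(\psi_k)$ and $e=\|u\|_{C^1}+q^{-2A}$. By \eqref{flow}, $\vartheta_k=\psi_{k+1}-\phi(\psi_{k+1})+O(q^{-2A})$. Let $\Gamma_k$ be the boundary point of $h+u$ with normal angle $\psi_k$. By \eqref{caustic}, both $\Gamma_k$ and $\Gamma_{k+1}$ lie within $O(e)$ of one line with normal angle $\vartheta_k$. The chord between them therefore has normal angle $\vartheta_k+O(qe)$.

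It follows that this polygon obeys the law of reflection, and hence \eqref{Laz}, up to $O(qe)$. Its vertices are thus within $O(q^3e)$ of those of the $q$-loop at $\Gamma_0$, which proves the assertion for $u=0$. The length is stationary at the loop with respect to the interior vertices, and chord lengths have bounded second derivatives. So the polygon and the loop differ in length by $O(q^7e^2)$. Up to $O(q^2e^2)$, the length of the polygon is
$$\sum_k(\Gamma_{k+1}-\Gamma_k)\cdot ie^{i\vartheta_k}=\sum_k2(h+u)(\psi_k)\sin\phi(\psi_k)+O(q^{-A}).$$
By \eqref{string}, the terms with $h$ add up to $I(\mu)+\frac23q\mu^3+O(q^{-A})$. Expanding $u\sin\phi$ in a Fourier series in $\theta$ gives the sum in \eqref{Lq}.
\end{proof}

Taking $u=0$, we see that $G_q=O(q^{-\infty})$ for a fixed domain, and that the points of $B_q$ have an asymptotic expansion in powers of $q^{-2}$,
\begin{equation}\label{expansion}
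\mathcal L(q)=I(\mu)+\tfrac23q\mu^3=\ell-\frac{\pi^3\lambda^3}{3q^2}+\cdots.
\end{equation}
By \eqref{identities}, $d\mathcal L/dq=\frac23\mu^3$ as formal series. Thus $\mathcal L$ determines $\mu$ as a series in $1/q$, and hence all the $I_m$.

\subsection{What the spectrum determines}
The singularities of $(1,q)$ orbits might be cancelled by those of other orbits. The next lemma shows that this affects very few $q$.

\begin{lem}\label{heard}
Let $\Omega\in\cD$ and $\ep>0$.
\begin{itemize}
\item[(a)] For all but $O(T^\ep)$ integers $q\le T$, a neighborhood of $B_q$ contains only lengths of $(1,q)$ orbits.
\item[(b)] If $\tilde\Omega\in\cD$ satisfies either hypothesis of Theorem \ref{domain}, then $\tilde I_m=I_m$ for all $m$, and $\tilde B_q=B_q$ for all but $O(T^\ep)$ integers $q\le T$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Sigma$ be the closure of the set of lengths less than $\ell$ of periodic orbits other than the $(1,q)$ orbits with $q\ge q_0$. By \eqref{Laz}, an orbit with one very short chord has short chords during two full turns. It then closes after one turn or is longer than $\ell$. Hence the orbits defining $\Sigma$ have chords bounded below, and boundedly many reflections. So $\Sigma$ consists of critical values of finitely many smooth functions on compact sets. By Yomdin's theorem \cite{Yo}, the critical values of a $C^k$ function of $n$ variables on a compact set have upper box dimension at most $n/k$. Thus $\Sigma$ can be covered by $O(T^\ep)$ intervals of length $T^{-3}$. By \eqref{expansion}, each of them meets $O(1)$ of the intervals $B_q$ with $q\le T$, and the $B_q$ are disjoint for large $q$. This proves (a).

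For large $q$ as in (a), every critical value $t_0$ of $L_q$ is a singularity of $w$ (compare \cite{HZ}, where this is proved near a circle). Otherwise $\chi w$ is smooth for some cutoff $\chi\ge0$ equal to $1$ near $t_0$. Let $\mathfrak m$ be the image under $L_q$ of the positive measure $\chi(L_q)\alpha_0\,ds$. By Theorem \ref{MM}, the Fourier transform of $\chi w$ as $\xi\to+\infty$ is a nonzero multiple of $\xi^{1/2}\widehat{\mathfrak m}(\xi)+O(\xi^{-1/2})$. So $\widehat{\mathfrak m}(\xi)=O(1/|\xi|)$, and $\mathfrak m$ has an $L^2$ density. Then $\mathfrak m([t_0-r,t_0+r])=o(r^{1/2})$, which is impossible at a critical value.

In (b) the perimeters agree. For the Laplace spectrum this was recalled in Section \ref{heat}. For the length spectrum, Yomdin's theorem and \eqref{expansion} show that $\ell$ is the least $t$ for which $\LS(\Omega)\cap(0,t)$ has positive upper box dimension.

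Call $q$ good if $B_q$ and $\tilde B_q$ both miss $\Sigma\cup\tilde\Sigma$. As above, all but $O(T^\ep)$ integers $q\le T$ are good. For large good $q$, an endpoint of $B_q$ belongs to the common length spectrum or singular support, and hence to some $\tilde B_{q'}$. By \eqref{expansion}, $q'=(\tilde\lambda/\lambda)^{3/2}q+o(1)$. There are infinitely many pairs of consecutive good integers, so $(\tilde\lambda/\lambda)^{3/2}$ is an integer. By symmetry so is its inverse. Therefore $q'=q$ for large good $q$, which gives $B_q\subset\tilde B_q$, and by symmetry $B_q=\tilde B_q$. The two expansions \eqref{expansion} must then coincide.
\end{proof}

\section{Proofs of Theorems \ref{main}--\ref{all}}

Theorem \ref{main} follows by applying Theorem \ref{domain} to find $\mathcal I$, and then Theorem \ref{Robin} to $K$ and $\tilde K\circ\mathcal I$. For Theorem \ref{domain}, we first list relations between two domains that force them to be isometric, and then derive these relations from the numbers $G_q$.

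From now on $f_j=\la fe^{-ijx}\ra$ denotes a Fourier coefficient in the Lazutkin coordinate. We put
$$d(\rho,\tilde\rho)=\min_{c,\pm}\|\rho(\psi)-\tilde\rho(c\pm\psi)\|_{C^0},$$
which vanishes exactly when the two domains are isometric.

\subsection{A criterion for isometry}
Call $\Omega\in\cX$ \emph{regular} if it satisfies the following two conditions.
\begin{itemize}
\item[(R1)] $a_j\ne0$ for all $j\ge1$.
\item[(R2)] For each $n$, the forms $P\mapsto|(aP)_j|^2$, $j>n$, on the trigonometric polynomials of degree at most $n$ span all Hermitian forms if $\cX=\cD$. If $\cX=\cS$, they span all Hermitian forms whose matrix in the basis $e^{ilx}$ is real.
\end{itemize}
Note that for $\Omega\in\cS$ the function $a$ is odd, so the $a_j$ are purely imaginary.

\begin{lem}\label{regular}
Regular domains are dense in $\cX$.
\end{lem}

\begin{proof}
For widely spaced indices $j>n$, the vectors $(a_{j-l})_{|l|\le n}$ have no entries in common. Since forms of rank one span, regularity follows from the non-vanishing of countably many nonzero polynomials, each in the real and imaginary parts (in $\cS$, the imaginary parts) of finitely many $a_j$ with $j\ge1$. Each such polynomial is continuous on the convex set $\cX$ and real analytic along segments. By Baire's theorem it suffices to show that none vanishes identically on $\cX$.

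Take $h=1+k^{-3}g(\psi)\cos k\psi$ and let $k\to\infty$. Then $y\to1$ and $x\to\psi$ uniformly, while $(\log y)_x=-\frac13g\sin k\psi+o(1)$. Since $V=y^2+8(\log y)_{xx}+8((\log y)_x)^2$, we get $V_j\to\frac49(g^2)_j$ for $j\neq0$. Here $g^2$ can be any positive trigonometric polynomial, even in the case of $\cS$. So any finitely many $a_j$, $j\ge1$, can be prescribed approximately.
\end{proof}

A \emph{test} consists of the following data: a trigonometric polynomial $P\ne0$, with real Fourier coefficients if $\cX=\cS$; a finite set $J\subset\Z$ containing $S=\{j:P_j\ne0\}$; and pairwise coprime integers $k_j\ge2$ for $j\in J$. We set $k_j=1$ for $j\notin J$, and
$$\Phi_j(a,P)=\pi^2(k_j^2+1)\Big(|(aP)_j|^2-\Re\big(\overline{P_j}\,(a^2P)_j\big)\Big),\qquad\Phi=\sum_{j\in\Z}\Phi_j.$$
Fix $\Omega\in\cX$. Let $\rho^*$ be a positive $C^3$ function, with associated quantities $\lambda^*,y^*,V^*,a^*,b^*$, the last four viewed as functions of its own Lazutkin coordinate. We say that $\rho^*$ \emph{passes} the test if there is a trigonometric polynomial $P^*$ such that
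\begin{itemize}
\item[(i)] $|P^*_j|=|P_j|$ for all $j$;
\item[(ii)] $|(a^*P^*)_j|=|(aP)_j|$ for $j\in J\setminus S$;
\item[(iii)] $\Im\big(\overline{P_j^*}\,(a^*P^*)_j\big)=\Im\big(\overline{P_j}\,(aP)_j\big)$ for $j\in S$;
\item[(iv)] $2\la b^*|P^*|^2\ra+\Phi(a^*,P^*)\le2\la b|P|^2\ra+\Phi(a,P)$.
\end{itemize}
By (i), $P^*$ ranges over a compact set, so passing a test is a closed condition on $\rho^*\in C^3$. It is also preserved when $\rho^*(\psi)$ is replaced by $\rho^*(c\pm\psi)$. Indeed, $a^*$ and $b^*$ become $\pm a^*(c'\pm x)$ and $b^*(c'\pm x)$, where $c'$ runs over $\T$ with $c$, and we replace $P^*$ by $P^*(c'+x)$ or $\overline{P^*(c'-x)}$.

\begin{lem}\label{criterion}
Let $\Omega$ be regular. If $\rho^*$ passes every test, $\lambda^*=\lambda$ and $\la V^*\ra=\la V\ra$, then $d(\rho,\rho^*)=0$.
\end{lem}

\begin{proof}
We first recover $a$. The tests with $P=1$ give $|a^*_j|=|a_j|$ for all $j$. After a rotation we may assume $a_1^*=a_1=i\zeta|a_1|$, where $|\zeta|=1$. For $j\ge2$ put $t_j=\bar\zeta a_j\overline{a_{j-1}}$, and define $t_j^*$ in the same way, so that $|t_j^*|=|t_j|$.

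Take $P=1+\xi\zeta e^{ix}$ with $|\xi|=1$, and let $J$ exhaust $\Z$. By compactness, one $P^*$ satisfies (i), (iii), and (ii) for all $j\notin S$. Multiplying it by a constant, we may assume $P^*=1+\xi^*\zeta e^{ix}$ with $|\xi^*|=1$. Then (iii) for $j=1$ and (ii) read
$$\Re\xi^*=\Re\xi,\qquad\Re(\overline{\xi^*}\,t_j^*)=\Re(\bar\xi\,t_j)\quad(j\ge2).$$
The choice $\xi=1$ gives $\Re t^*_j=\Re t_j$. If $\cX=\cS$, this test is allowed because $\zeta=\pm1$; the $t_j$ are then real, and so $t_j^*=t_j$. If $\cX=\cD$, we also take $\xi=i$, which forces $\xi^*=\pm i$. We find that either $t_j^*=t_j$ for all $j$, or $t_j^*=\overline{t_j}$ for all $j$. By (R1) and induction, $a_j^*=a_j$ in the first case and $a_j^*=-\zeta^{2j}\overline{a_j}$ in the second. The second case says that $a^*(x)=-a(c'-x)$ for some $c'$. After a reflection if necessary, we therefore have $a^*=a$, and hence $V^*=V$.

We now recover $y$. Let $P=\sum_{|l|\le n}y_le^{ilx}$, which has real coefficients if $\Omega\in\cS$. By (R2), the Hermitian form
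$$R\longmapsto\la|P|^2\ra\la|R|^2\ra-|\la R\bar P\ra|^2$$
is a linear combination of finitely many forms $|(aR)_j|^2$ with $j>n$. Take a test in which $J$ contains these indices. The form vanishes at $P$, so by (ii) it vanishes at $P^*$. Thus $P^*$ is a unimodular multiple of $P$, and the two terms $\Phi$ in (iv) cancel. Since $b-b^*=(y^{*2}-y^2)/8$, letting $n\to\infty$ gives
$$\la y^2(y^{*2}-y^2)\ra\ge0.$$
On the other hand, $V^*=V$ means that $8(y^*y_x-yy^*_x)_x=yy^*(y^{*2}-y^2)$, and so
$$\la yy^*(y^{*2}-y^2)\ra=0.$$
Subtracting, we obtain $\la y(y^*+y)(y^*-y)^2\ra\le0$. Hence $y^*=y$. Finally, $y$ and $\lambda$ determine $\psi=\int_0^x y$ and $\rho=\lambda^3y^{-3}$.
\end{proof}

\subsection{Proof of Theorem \ref{domain}}
Let $\mathcal F_N$ be the set of $\Omega\in\cX$ that have a \emph{partner} $\tilde\Omega\in\cD$ with the following properties:
\begin{itemize}
\item $\tilde\rho\ge1/N$, $\|\tilde\rho\|_{C^4}\le N$ and $d(\rho,\tilde\rho)\ge1/N$;
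\item $\tilde I_m=I_m$ for all $m$;
\item the set $E=\{q:\tilde G_q\ne G_q\}$ has at most $NT^{1/100}$ elements in $[1,T]$, for all $T\ge1$.
\end{itemize}
By Lemma \ref{heard}, every $\Omega$ for which Theorem \ref{domain} fails belongs to some $\mathcal F_N$. We shall prove that each $\mathcal F_N$ is nowhere dense.

Suppose instead that $\mathcal F_N$ is dense in a nonempty open set $\mathcal U\subset\cX$, and choose a regular $\Omega_0\in\mathcal U$, with support function $h_0$. Take the closure in $C^3$ of the set of smooth functions with $\rho^*\ge1/N$ and $\|\rho^*\|_{C^4}\le N$. Let $\cK$ be its compact subset on which the distance $d$ to $\Omega_0$ is at least $1/N$, and $\lambda^*$ and $\la V^*\ra$ take the same values as for $\Omega_0$.

\begin{lem}\label{key}
Any finitely many tests for $\Omega_0$ are passed by a common element of $\cK$.
\end{lem}

By compactness, some element of $\cK$ then passes all tests. This contradicts Lemma \ref{criterion}, so it only remains to prove Lemma \ref{key}.

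\begin{proof}
Fix $M\ge1000$ such that $\mathcal U$ contains a $C^{M-1}$ neighborhood of $h_0$ in $\cX$. Let $Q\to\infty$ and put $\eta=Q^{-M}$. Implied constants may depend on $N$, $M$, $\Omega_0$ and the tests, but not on $Q$.

\emph{Step 1: the perturbation.} To each test we assign $\lfloor Q^{1/3}\rfloor$ integers $\omega\in[Q,Q+Q^{3/4}]$, called its \emph{carriers}, such that $k_j$ divides $\omega+j$ for all $j\in J$. By the Chinese remainder theorem this can be done with all the carriers of all the tests at mutual distance at least $Q^{1/3}$. For each test define a smooth function $R$ by $R_j=i\pi^2k_j^2(aP)_j$. With $x,y,a$ those of $\Omega_0$, consider
\begin{equation}\label{probe}
h_0+\frac{2\eta}y\sum_\omega\Re\Big(e^{i\omega x}\big(P+R/\omega\big)\Big),
\end{equation}
where $P$ and $R$ belong to the test of $\omega$. If $\cX=\cS$, the numbers $P_j$ and $R_j$ are real, so this function is even. The added term is $O(Q^{k+1/3-M})$ in $C^k$. Hence \eqref{probe} lies in $\mathcal U$ for large $Q$.

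Choose $\Omega\in\mathcal F_N$ whose support function $h$ is within $Q^{-2M}$ of \eqref{probe} in $C^M$, and let $\tilde\Omega$ be a partner of $\Omega$. Both depend on $Q$. Since $\rho$ is bounded in $C^{M-3}$, Lemma \ref{apriori} shows that $\tilde\rho$ is bounded in $H^{M-3}$.

\emph{Step 2: linearization of both domains.} Write $h=h_\flat+u$ with $h_\flat=h_0$. Write $\tilde h=\tilde h_\flat+\tilde u$, where $\tilde h_\flat$ is the part of the Fourier series of $\tilde h$ in $\psi$ with frequencies at most $Q^{2/3}$. For either domain, the symbols $x,y,a,b,\phi,\nu,\theta$ will refer to the first summand, and we set $v=uy$. Everything in this step holds for both domains, so we omit the tildes.

The function $\rho_\flat$ is bounded below, and the Sobolev and Bernstein inequalities give
$$\|\rho_\flat\|_{C^{M-4+k}}\lesssim_k Q^{2k/3},\qquad\|v\|_{C^{M-4}}\lesssim1,\qquad\|u\|_{C^1}\lesssim Q^{-2(M-3)/3}.$$
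Let $c_0=1/(2\max k_j)$, the maximum being over all the tests. For $c_0Q\le q\le Q^2$, Lemma \ref{loop} applies with an error $O(\eta Q^{-10})$. Since $G_q$ is the oscillation of $L_q$, the following hold up to that error, for every positive multiple $n$ of $q$:
\begin{equation}\label{osc}
|c(q,q)|\le G_q\le8\pi\sum_{l\ge1}|c(q,lq)|,\qquad G_q\ge8\pi|c(q,n)|-8\pi\sum_{l\ge2}|c(q,ln)|.
\end{equation}
For the last inequality, average $L_q$ over the translations of $\theta$ by multiples of $2\pi/n$. This does not increase the oscillation.

Put $\ep=\pi/q$. For $m\ge2$, a polynomial of weight at most $2m$ in $\rho_\flat$ is $O(Q^{2(2m-4)/3})$ in $C^{M-8}$, so its product with $\mu^{2m}$ is $O(\ep^4)$. Hence \eqref{nu} gives, for a suitable origin of $\theta$,
\begin{equation}\label{theta}
\theta=x+\ep^2a+O(\ep^4)\ \text{ in }C^{M-7},\qquad\frac{\sin\phi}\nu=1+\ep^2b+O(\ep^4)\ \text{ in }C^{M-8}.
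\end{equation}
In particular the $c(q,n)$ are the Fourier coefficients in $\theta$ of a function bounded in $C^{M-8}$. So
\begin{equation}\label{tail}
\sum_{n\ge Q^{11/10}/2}|c(q,n)|=O(\eta Q^{-10}).
\end{equation}
For $c_0Q\le n\le3Q^{11/10}$, the function $\cE=\nu^{-1}\sin\phi\;e^{-in(\theta-x)}$ equals $1+O(n/q^2)$ in $C^{M-8}$, and
\begin{equation}\label{local}
c(q,n)=(v\cE)_n=\sum_{|m|\le Q^{1/10}}v_{n-m}\,\cE_m+O(\eta Q^{-10}).
\end{equation}
Indeed, among the omitted terms, those with $|m|\le n/2$ have $v_{n-m}=O(\eta Q^4)$ and contribute $O(\eta Q^{4-(M-9)/10})$. The others have $v_{n-m}=O(Q^{-M/2})$ and contribute $O(Q^{9-3M/2})$.

\emph{Step 3: the partner carries a similar oscillation.} Fix one test. We choose a carrier $\omega$ of this test such that $E$ contains none of the integers
$$(\omega+j)/k_j\quad(j\in J),\qquad\qquad l\omega+j\quad(1\le l\le Q^{1/10},\ |j|\le Q^{1/5}).$$
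This is possible: only $O(Q^{11/1000})$ elements of $E$ are relevant, each of them rules out $O(Q^{1/10})$ carriers, and there are $\lfloor Q^{1/3}\rfloor$ to choose from.

For $\Omega$ the coefficients $v_n$ can be read off from \eqref{probe}. By \eqref{tail} and \eqref{local}, the multiples of $q$ at distance more than $Q^{1/4}$ from all carriers contribute $O(\eta Q^{-9})$ to the sums in \eqref{osc}. Therefore
\begin{equation}\label{Gknown}
G_q=8\pi|c(q,n)|+O(\eta Q^{-9})\qquad\text{for }n=\omega+j,\quad|j|\le Q^{1/5},\quad q\in\{n,n/k_j\}.
\end{equation}
For the same $j$ and $2\le l\le Q^{1/10}$ we also get
$$G_{\omega+j}\lesssim\eta\big(|P_j|+Q^{-1}(1+|j|)^{-2}\big),\qquad G_{l\omega+j}\lesssim\eta Q^{-9}.$$

At all the integers $n=l\omega+j$ above we have $\tilde G_n=G_n$. So \eqref{osc} and \eqref{local}, applied to $\tilde\Omega$ with $q=n$, yield
$$|\tilde v_n|\le G_n+\frac CQ\sum_{|m|\le Q^{1/10}}\frac{|\tilde v_{n-m}|}{(1+|m|)^4}+O(\eta Q^{-10}).$$
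We start from $\tilde v_n=O(\eta Q^4)$ and apply this inequality thirteen times, each time shrinking the range of $j$ by $Q^{1/10}$. For $|j|\le\frac12Q^{1/5}$ and $2\le l\le Q^{1/10}$ we obtain
\begin{equation}\label{vtilde}
|\tilde v_{\omega+j}|\lesssim\eta\big(|P_j|+Q^{-1}(1+|j|)^{-2}\big),\qquad|\tilde v_{l\omega+j}|\lesssim\eta Q^{-9}.
\end{equation}

Now fix $j\in\Z$ and let $n=\omega+j$. By \eqref{tail}, \eqref{local} and \eqref{vtilde}, we have $\sum_{l\ge2}|\tilde c(q,ln)|=O(\eta Q^{-8})$ for $q\in\{n,n/k_j\}$. Comparing \eqref{osc} for $\tilde\Omega$ with \eqref{Gknown}, we conclude that
\begin{equation}\label{compare}
\begin{aligned}
|\tilde c(n,n)|&=|c(n,n)|+O(\eta Q^{-8}),\\
|\tilde c(n/k_j,n)|&\le|c(n/k_j,n)|+O(\eta Q^{-8}).
\end{aligned}
\end{equation}

\emph{Step 4: passage to the limit.} For either domain put
$$p(x)=\eta^{-1}\sum_{|j|\le Q^{1/5}/2}v_{\omega+j}\,e^{ijx}.$$
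Then $p=P+R/\omega+O(Q^{-3})$. Along a subsequence, the same for all our tests, $\tilde\rho$ and $\tilde\rho_\flat$ converge in $C^3$ to some $\rho^*$, and by \eqref{vtilde} $\tilde p$ converges uniformly to some $P^*$. By \eqref{I12}, $\rho^*\in\cK$. We claim that $P^*$ satisfies (i)--(iv).

Let $j$ be fixed, $n=\omega+j$ and $k\in\{1,k_j\}$. Expanding $\cE$ by means of \eqref{theta}, with $\ep=\pi k/n$, we get for both domains
\begin{equation}\label{star}
\frac{c(n/k,n)}\eta=p_j-\frac{i\pi^2k^2}n(ap)_j+\frac{\pi^2k^2}{n^2}(bp)_j-\frac{\pi^4k^4}{2n^2}(a^2p)_j+O(Q^{-3}).
\end{equation}
The first line of \eqref{compare} now gives (i).

If $j\notin S$, the choice of $R$ makes $c(n/k_j,n)=O(\eta Q^{-2})$. By \eqref{compare} the same holds for $\tilde c(n/k_j,n)$. Therefore
\begin{equation}\label{side}
\omega p_j\to i\pi^2k_j^2(aP)_j,\qquad\omega\tilde p_j\to i\pi^2k_j^2(a^*P^*)_j\qquad(j\notin S).
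\end{equation}
Consequently $\omega|c(n,n)|/\eta\to\pi^2(k_j^2-1)|(aP)_j|$, and similarly for $\tilde\Omega$. As $k_j\ge2$ on $J$, this proves (ii).

For $j\in J$, \eqref{star} gives
\begin{align*}
Z_j&:=\frac{n\big(|c(n/k_j,n)|^2-|c(n,n)|^2\big)}{\pi^2(k_j^2-1)\eta^2}\\
&=2\Im\big(\overline{p_j}\,(ap)_j\big)+\frac1\omega\Big(2\Re\big(\overline{p_j}\,(bp)_j\big)+\Phi_j(a,p)\Big)+O(Q^{-2}),
\end{align*}
and \eqref{compare} gives $\tilde Z_j\le Z_j+O(Q^{-7})$. In the limit, the left side of (iii) is at most the right side for each $j\in S$. Both sides sum to zero over $S$, because $a$ and $a^*$ are real. This proves (iii).

For the same reason $\sum_{j\in\Z}\Im(\overline{p_j}\,(ap)_j)=0$. By \eqref{side} and dominated convergence, which \eqref{vtilde} justifies,
$$2\omega\sum_{j\in J}\Im\big(\overline{\tilde p_j}\,(\tilde a\tilde p)_j\big)=-2\omega\sum_{j\notin J}\Im\big(\overline{\tilde p_j}\,(\tilde a\tilde p)_j\big)\longrightarrow2\pi^2\sum_{j\notin J}|(a^*P^*)_j|^2.$$
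The limit is $\sum_{j\notin J}\Phi_j(a^*,P^*)$. Hence $\omega\sum_{j\in J}\tilde Z_j$ tends to the left side of (iv). In the same way $\omega\sum_{j\in J}Z_j$ tends to the right side. This proves (iv).
\end{proof}

\subsection{Proof of Theorem \ref{Robin}}
We need two generic properties of the domain.

\begin{lem}\label{complete}
For generic $\Omega\in\cX$ the following holds. If $f\in C^\infty(\T)$, with $f$ even in the case $\cX=\cS$, and $\int fD_m\,d\psi=0$ for all $m$, then $f=0$.
\end{lem}

\begin{proof}
Let $F$ be a positive smooth function, even if $\cX=\cS$, and let $\ep>0$. The set of $\Omega\in\cX$ for which $F$ is at distance less than $\ep$ in $H^{-1}(\T)$ from the span of the $D_m$ is open. It suffices to prove that it is dense, since we can then let $\ep=1/N$ and let $F$ run over the functions $2+\cos j\psi$ and, in $\cD$, $2+\sin j\psi$.

Fix $h\in\cX$ and a large $M$, and put
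$$h_Q=h+Q^{-M-2}g\cos Qx,\qquad g=(2\lambda^4\rho F)^{1/2},\qquad Q\in\mathbb N.$$
Then $h_Q\in\cX$ for large $Q$, and $h_Q\to h$ in $C^{M+1}$. We shall find finitely many real numbers $c_m$, with $m>M$, such that
\begin{equation}\label{goal}
Q^{2M}\sum_mc_m(\lambda/Q)^{2m}D_m(h_Q)\longrightarrow F\qquad\text{in }H^{-1}.
\end{equation}
As $M$ is arbitrary, this proves the density. Expand $D_m(h_Q)$ about $h$ by Taylor's formula. The term of order zero contributes $O(Q^{2M-2m})$ to \eqref{goal}. Since $D_m$ has weight at most $2m$, the cubic remainder contributes $O(Q^{-M})$.

In the quadratic term, only the monomials with all $2m$ derivatives on the increment of $\rho$ survive in the limit. By homogeneity their coefficients are $\rho^{-2-(2m+1)/3}$ times their values at the unit circle. To leading order the increment is $-Q^{-M}gy^{-2}\cos Qx$, and its frequency in $\psi$ is $Q/y$. The terms containing $e^{\pm2iQx}$ tend to zero in $H^{-1}$, and the others are computed by Lemma \ref{circle}. So the quadratic terms in \eqref{goal} converge to
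$$\sum_mc_m\sigma_m\,\rho^{-2-(2m+1)/3}\Big(\frac\lambda y\Big)^{2m}\frac{g^2}{2y^4}=F\sum_mc_m\sigma_m.$$

It remains to choose the $c_m$ so that $\sum c_m\sigma_m=1$ and the linear terms tend to zero. Apply \eqref{var} with $u=ge^{iQx}$ and $\dot\mu=0$, and substitute $\mu=\lambda\tau/Q$. By \eqref{nu},
$$e^{-iQx}Xe^{iQx}=i\tau+\tau Y,$$
where $Y$ is a series in positive powers of $1/Q$ whose coefficients are differential operators, polynomial in $\tau$. Expand $z\coth z$ about $z=i\tau$. Its value there is $\tau\cot\tau$, and its derivatives lie in $\C[\tau,\cot\tau]$. So in each coefficient of the expansion of $e^{-iQx}(X\coth X)e^{iQx}$ in powers of $1/Q$, the functions of $\tau$ that occur lie in $\tau\,\C[\tau,\cot\tau]$. The other factors in \eqref{var} contribute polynomials in $\tau$. Dividing by $\mu\rho\sin\phi$, we get an identity of formal series
$$\sum_m\tau^{2m}(\lambda/Q)^{2m}\dot D_m=e^{iQx}\sum_{l\ge0}Q^{2-l}\,T_l(x,\tau).$$
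Here each $T_l$ is a finite sum of smooth functions of $x$ times elements of
$$\cV=\C[\tau,\tau^{-1}]+\tau^{-1}\C[\tau,\cot\tau].$$
The left side shows that each $T_l$ is a power series in $\tau^2$, and that only finitely many $l$ contribute to a given power of $\tau$.

Let $\cV_0\subset\cV$ be the finite dimensional space spanned by the functions $T_l(x,\cdot)$, for $l\le M$ and $x\in\T$, and their complex conjugates. The functions $\tau$ and $\cot\tau$ are algebraically independent, and $\beta-\beta^2$ contains the monomial $2\tau^{-3}\cot\tau$. Hence $\beta-\beta^2\notin\cV$. As $\cV$ contains all polynomials, no element of $\cV_0$ has the coefficient $\sigma_m$ at $\tau^{2m}$ for all $m>M$. By linear algebra there is a finitely supported real sequence $(c_m)_{m>M}$ that annihilates the coefficient sequences of $\cV_0$ and has $\sum c_m\sigma_m=1$. With this choice only $l>M$ contributes, and the linear terms in \eqref{goal} are $O(1/Q)$.
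\end{proof}

The second property is of a standard kind (compare \cite{PS}). We give the proof in order to cover $\cS$.

\begin{lem}\label{simple}
For generic $\Omega\in\cX$ and all large $q$, the longest $(1,q)$ orbit is non-degenerate and unique, up to the reflection if $\cX=\cS$.
\end{lem}

\begin{proof}
Cover $\cX$ by countably many open sets on each of which $q_0$ can be taken constant, and fix one of them and $q\ge q_0$. The longest $(1,q)$ orbits are the convex $q$-gons of maximal perimeter in $\overline\Omega$, and the stated property is open. For density, choose such a polygon $\gamma$. Replace $h$ by $h-t\chi$ with $t>0$ small, where $\chi\ge0$ vanishes exactly at the normal angles of the vertices of $\gamma$, with $\chi''>0$ there. In $\cS$ we take $\chi$ even, vanishing in the same way at the mirror images of these angles.

The new domain lies in the old one and still contains $\gamma$. So each of its maximal polygons is maximal in the old domain, with vertices among the points of contact. By uniqueness of loops, it is $\gamma$ or its mirror image. At the vertices the tangent lines are unchanged and the curvature has increased. This adds a negative diagonal matrix to the Hessian of the perimeter in arc length, which thus becomes negative definite.
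\end{proof}

Let $\Omega$ have both properties, and let $K_1,K_2$ be as in Theorem \ref{Robin}. Let $f=K_2-K_1$ if $\cX=\cD$, and let $f$ be the even part of $K_2-K_1$ if $\cX=\cS$. By Lemmas \ref{heard}(a) and \ref{simple}, Theorem \ref{GM} applies to the longest $(1,q)$ orbit for infinitely many $q$. For these $q$ it gives $\sum_kf(b_k)/\sin\phi_k=0$.

By the last assertion of Lemma \ref{loop}, this sum is, to any order in $1/q$, a sum over $q$ equally spaced values of $\theta$. Since $f$ is smooth, it agrees to any order with the corresponding integral. Using \eqref{identities}, we obtain the asymptotic expansion
$$\sum_k\frac{f(b_k)}{\sin\phi_k}\sim\frac12\int_\T\frac{f\,d\psi}{\nu\sin\phi}=\frac12\sum_{m\ge0}(2m+1)\mu^{2m-2}\int_\T f\rho\,D_m\,d\psi.$$
The left side vanishes along a sequence $\mu\to0$, so all the coefficients vanish. Lemma \ref{complete}, applied to $f\rho$, gives $f=0$.

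This finishes the proof for $\cD$. For $\cS$ it shows that $K_2-K_1$ is odd. Since $K_1$ and $\kappa$ are even, the difference of the invariants \eqref{Zayed} of $K_2$ and $K_1$ is $\int(K_2-K_1)^2ds$. Hence $K_1=K_2$. \qed

\subsection{Proof of Theorem \ref{all}}
Rescale so that $\ell=2\pi$, and let $\tilde\Omega$ be a smooth bounded domain isospectral to $\Omega$. By Section \ref{heat}, $\tilde\Omega$ is simply connected with perimeter $2\pi$. So $f=\tilde\kappa-1$ has mean zero, and $\|f\|_{L^\infty}^2\le2\|f\|_{L^2}\|f_s\|_{L^2}$. The first invariant in \eqref{Melrose} gives $\|f\|_{L^2}=O(\delta)$. The second gives
$$\|f_s\|_{L^2}^2\lesssim1+\int f^4\,ds\lesssim1+\|f_s\|_{L^2}.$$
Thus $\|f_s\|_{L^2}=O(1)$ and $\|f\|_{L^\infty}=O(\delta^{1/2})$. For small $\delta$ the domain $\tilde\Omega$ is therefore strictly convex, as in \cite[Section 2]{HZ}, and Theorem \ref{domain} applies. \qed

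\end{document}
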